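\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathcal X}\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\DL}{\nu_{\mathrm{DL}}}
\newcommand{\la}{\lessapprox}\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\inj}{inj}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\hgt}{ht}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The Doeblin--Lenstra law in dimension zero]{Khintchine's theorem and the Doeblin--Lenstra law in dimension zero}
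\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the metric theory of Diophantine approximation on fractals requires neither self-similarity nor positive dimension. Suppose that the digits of a real number are produced by a random source which has a short memory and never stays deterministic for too long. We prove that the number obeys Khintchine's dichotomy, is normal for continued fractions, and satisfies the Doeblin--Lenstra and L\'evy--Khintchine laws with almost square-root error and with central limit theorems. This applies to every translate of a random subseries of $\sum 1/n!$, which ranges over a set of Hausdorff dimension zero. We also prove that on a compact quotient of $\SL_2(\R)$ every horocycle orbit equidistributes along the sums of distinct factorials.

These results follow from an effective equidistribution theorem for non-stationary fractal measures, whose exponent is polynomial in the non-concentration exponent of the measure.
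\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\theta$ be irrational, let $p_k/q_k$ be its continued fraction convergents, and put
\[
\Theta_k=q_k|q_k\theta-p_k|.
\]
For Lebesgue-almost every $\theta$, the L\'evy--Khintchine theorem gives $k^{-1}\log q_k\to\lambda:=\pi^2/(12\log2)$. The Doeblin--Lenstra law, proved in \cite{BJW}, says that $(\Theta_k)$ is distributed according to
\[
d\DL(z)=\frac{\min(1,\,z^{-1}-1)}{\log 2}\,dz,\qquad 0\le z\le1 .
\]
For $\psi:\N\to(0,\infty)$, let $W(\psi)$ be the set of $\theta$ for which $|q\theta-p|<\psi(q)$ has infinitely many solutions $(p,q)\in\Z\times\N$. If $\psi$ is non-increasing, Khintchine's theorem says that $W(\psi)$ is null or conull according as $\sum\psi(q)$ converges or diverges.

\subsection{Mahler's Problem in Dimension Zero}

Mahler \cite{Mahler} asked how well points of the Cantor set can be approximated by rationals. After the advances in \cite{Weiss,KLW,EFS,SW,Yu,KL,DJ}, B\'enard, He and Zhang \cite{BHZ} proved Khintchine's dichotomy for all self-similar measures on the line. It has since been extended to $\R^d$ \cite{BHZ2} and to smooth images of self-similar measures \cite{Shao}.

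All of these works concern measures of positive dimension, and some further hypothesis is needed, since the badly approximable numbers carry very regular measures. It is therefore natural to ask how much randomness makes a number behave typically, and of what kind. For normality in integer bases there are results on Cantor sets of dimension zero; see \cite{BL} and its references. We know of no such result for Khintchine's theorem or for continued fractions.

There is an absolute constant $\kappa>0$ for which the three theorems of this introduction hold. Let $(r_n)$ be a positive, decreasing, summable sequence with
\begin{equation}\label{eq:adm}
\log(r_n/r_{n+1})\le\bigl(\log(1/r_n)\bigr)^{\kappa}\quad\text{for all large }n .
\end{equation}
Let $\omega_1,\omega_2,\dots$ be independent and uniform in $\{0,1\}$, let $\alpha$ be any real number, and put
\begin{equation}\label{eq:series}
\theta=\alpha+\sum_{n\ge1}\omega_nr_n .
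\end{equation}
One may take $r_n=1/n!$, $r_n=n^{-n}$ or $r_n=2^{-\lfloor n^{1+\kappa}\rfloor}$. In each of these cases $\theta$ lies in a compact set of Hausdorff dimension zero.

\begin{thm}\label{thm:i1}
Let $\theta$ be as in \eqref{eq:series} and let $\psi$ be non-increasing. Then
\[
\PP(\theta\in W(\psi))=\begin{cases}0&\text{if }\sum_q\psi(q)<\infty,\\ 1&\text{if }\sum_q\psi(q)=\infty.\end{cases}
\]
\end{thm}

\subsection{The Doeblin--Lenstra Law}

Aggarwal and Ghosh \cite{AG} obtained an error term and a central limit theorem in the Doeblin--Lenstra law. On the line, their results cover Lebesgue measure and self-similar measures with a single contraction ratio. The same error term holds in dimension zero.

\begin{thm}\label{thm:i2}
Let $\theta$ be as in \eqref{eq:series}, let $F:[0,1]\to\R$ be Lipschitz, and let $\e>0$. Almost surely,
\[
\frac1N\sum_{k=1}^NF(\Theta_k)=\int_0^1F\,d\DL+O\bigl(N^{-1/2}\log^{3/2+\e}N\bigr).
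\]
\end{thm}

Both theorems are special cases of Theorem~\ref{thm:dio}. That theorem allows dependent digits, and it includes central limit theorems.

\subsection{Sparse Horocycle Orbits}

Horocycle orbits on compact quotients are known to equidistribute along $n^{1+\gamma}$ for small $\gamma>0$ \cite{Ven}, and along integers with missing digits as a consequence of \cite[Thm.~C]{BHZ}. These sets have at least $N^c$ elements up to $N$. The set of sums of distinct factorials has only $N^{O(1/\log\log N)}$, and it is covered by the following theorem. Write $u(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$.

\begin{thm}\label{thm:i3}
Let $\X$ be the quotient of $\SL_2(\R)$ by a cocompact lattice, with Haar probability measure $\mu_\X$. Let $(m_j)$ be positive integers with $m_{j+1}\ge2m_j$ for all $j$, and $\log(m_{j+1}/m_j)\le(\log m_j)^\kappa$ for large $j$. Let $\cN$ be the set of finite sums of distinct $m_j$. Then for every $x\in\X$ and $f\in C(\X)$,
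\[
\frac1{\#(\cN\cap[0,N])}\sum_{n\in\cN\cap[0,N]}f(u(n)x)\longrightarrow\mu_\X(f).
\]
\end{thm}

\subsection{Strategy of Proof}

We follow the three-phase scheme of \cite{BHZ}, which builds on \cite{BFLM,BH}. One shows that the expanding translates of the measure acquire a small positive dimension, raises this dimension nearly to $3$ by a projection theorem, and concludes by mixing. If the source makes one random choice every $\ell$ digits, the scheme gives a rate $2^{-c(\ell)T}$ at time $T$. In dimension zero $\ell$ grows with $T$, so everything depends on the size of $c(\ell)$. We prove that $c(\ell)\ge\ell^{-O(1)}$.

The main difficulty is the iteration. Each step gains very little, so the number of steps grows like a power of $\ell$. An iteration which loses a fixed proportion of the available scales at every step would then take a time exponential in $\ell$. We instead follow a whole profile of bounds, one for each scale. Each step only involves a short window of scales. We choose the profile so gently curved that its concavity costs less than the projection theorem gains.

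We also need Bourgain's projection theorem \cite{Bou} with polynomial constants, and we include a proof. The reduction to a sum-product statement is Bourgain's; see also \cite{OSW}. The idea of applying Mann's theorem to the branching levels of a tree comes from the $p$-adic work \cite{SG}.

No step uses stationarity. Dependence between the digits costs one factor per step, namely the number of states of the source, and the gain absorbs it. Finally, we pass to continued fractions through the observable of \cite{AG}. Their multi-equidistribution condition (EMEI) asks for an exponential rate, which a measure of dimension zero cannot have. We replace it by a conditional estimate over short time windows.

\section{Main results}

\subsection{Effective equidistribution and the Condition (SM)}

Let $G=\SL_2(\R)$, let $\Gamma$ be a lattice in $G$, and let $\X=G/\Gamma$ carry the Haar probability measure $\mu_\X$. Put
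\[
a_t=\begin{pmatrix}2^{t/2}&0\\0&2^{-t/2}\end{pmatrix},\qquad\text{so that}\qquad a_tu(s)a_{-t}=u(2^ts).
\]

\begin{defn}
A \emph{source} consists of finite sets of states $V_0,V_1,\dots$ and of probability measures $p_{k,v}$ on $[-1,1]\times V_{k+1}$, for $k\ge0$ and $v\in V_k$. It starts from a random pair $(\theta_0,v_0)\in\R\times V_0$ with an arbitrary law. Given the $\sigma$-algebra $\cF_k$ generated by everything produced up to step $k$, the pair $(d_{k+1},v_{k+1})$ has law $p_{k,v_k}$. We put
\[
\theta_k=\theta_0+\sum_{j=1}^kd_j2^{-j},\qquad\theta=\lim_k\theta_k,\qquad\xi_k=2^k(\theta-\theta_k)\in[-1,1].
\]
Let $\mu_{k,v}$ be the law of $\xi_k$ given $v_k=v$. Level $k$ is \emph{$\ell$-spread} if $\mu_{k,v}(I)\le1/2$ for all $v\in V_k$ and all closed intervals $I$ of length $2^{-\ell}$.
\end{defn}

The digits $d_k$ are real, so overlaps are allowed. Sources with one state at each level produce series of independent terms. Our main dynamical result is the following.

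\begin{thm}\label{thm:eq}
There is an absolute constant $A\ge1$, and for each $\Gamma$ a constant $\ell_0$, with the following property. Let $\ell\ge\ell_0$ and $T\ge1$ be integers. Consider a source with $\theta_0=0$ such that the levels $0\le k\le T-\ell$ are $\ell$-spread, and $\#V_k\le2^{T/\ell^A}$ for all $k\le T$. Then for all $x\in\X$ and all bounded Lipschitz functions $f$,
\[
\E f(a_Tu(\theta)x)=\mu_\X(f)+O_\Gamma\bigl(\inj(x)^{-1}\,2^{-T/\ell^A}\,\|f\|_\Lip\bigr).
\]
\end{thm}

Put $\kappa_0=1/(400A)$ and $\kappa=\kappa_0/2$.

\begin{defn}
A source satisfies \emph{Condition (SM)}, for \emph{spread with short memory}, if for all large $k$ the level $k$ is $\lceil k^{\kappa_0}\rceil$-spread and $\#V_k\le2^{k^{\kappa_0}}$.
\end{defn}

\begin{rem}\label{rem:ex}
Condition (SM) holds in the following cases.

(a) \emph{The series \eqref{eq:series}.} For each $k\ge1$ such that $(2^{-k-1},2^{-k}]$ contains a term of the sequence, select one such term $r_n$ and put $d_k=2^k\omega_nr_n$. Put $d_k=0$ for the other $k$. Collect $\alpha$ and the unselected terms into $\theta_0$. By \eqref{eq:adm}, the gap after a selected index $k$ is $O(k^\kappa)$. So for large $k$, the variable $\xi_k$ has an independent summand with two equally likely values more than $2^{-k^{\kappa_0}}$ apart.

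(b) \emph{Independent binary digits with $\PP(d_k=1)=k^{-\kappa}$.} The $\lceil k^{\kappa_0}\rceil$ digits after $k$ take any given value with probability $o(1)$, and an interval of the relevant length allows at most three values.

(c) \emph{Non-atomic self-similar measures of finitely many contracting similarities.} Let $w_k$ be the shortest prefix of the random coding whose cylinder has diameter at most $2^{-k-1}$. Let $\theta_k$ be the image under $w_k$ of a fixed point of the attractor, and let $v_k$ be the signed ratio of $w_k$. Then $\#V_k\le k^{O(1)}$ for large $k$, and $\ell$ is bounded. Here Theorem~\ref{thm:eq} recovers \cite[Thm.~B]{BHZ}.
\end{rem}

\begin{rem}
Neither half of Condition (SM) can be dropped. Numbers with independent partial quotients uniform in $\{1,2\}$ are badly approximable. With cylinders as states, they are produced by a source with bounded $\ell$ and $2^{O(k)}$ states. On the other hand, $\sum\omega_n2^{-3^n}$ needs one state and almost surely has irrationality exponent at least $3$. Our constant $\kappa$ is computable but small, and we do not determine its best value. In particular the case $r_n=2^{-n^2}$ is not covered.
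\end{rem}

\subsection{Diophantine approximation}

\begin{thm}\label{thm:dio}
Let $\theta$ be produced by a source satisfying Condition \textup{(SM)}, and let $F:[0,1]\to\R$ be Lipschitz.
\begin{itemize}
\item[(i)] For every non-increasing $\psi$, the probability that $\theta\in W(\psi)$ is $0$ if $\sum\psi(q)<\infty$, and $1$ otherwise.
\item[(ii)] Almost surely $\theta$ is normal for continued fractions, and for every $\e>0$ the quantities
\[
\sum_{k=1}^NF(\Theta_k)-N\DL(F)\qquad\text{and}\qquad\log q_N-\lambda N
\]
are $O(N^{1/2}\log^{3/2+\e}N)$.
\item[(iii)] After division by $\sqrt N$, each of these quantities converges in law to a centred normal distribution, possibly degenerate. Its variance does not depend on the source, and so is the same as for Lebesgue measure.
\end{itemize}
\end{thm}

\begin{rem}
Theorems~\ref{thm:i1} and~\ref{thm:i2} follow from Theorem~\ref{thm:dio} and Remark~\ref{rem:ex}(a).

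To deduce Theorem~\ref{thm:i3}, we may take $f$ Lipschitz. For large $J$, choose $T$ with $2^{T-2}<m_J\le2^{T-1}$, and put $\ell=\lceil T^{\kappa_0}\rceil$. As in Remark~\ref{rem:ex}(a), the number $\theta=2^{-T}\sum_{j\le J}\omega_jm_j$ is produced by a one-state source with $\theta_0=0$. For each $k\le T-\ell$, some $m_j$ with $j\le J$ lies in $(2^{T-k-\ell},2^{T-k-1}]$, so level $k$ is $\ell$-spread. Let $\cN_J$ be the set of sums of distinct $m_j$ with $j\le J$. Since $u(2^T\theta)x=a_Tu(\theta)a_{-T}x$ and $\X$ is compact, Theorem~\ref{thm:eq} shows that the average of $f(u(n)x)$ over $\cN_J$ tends to $\mu_\X(f)$, uniformly in $x$. Finally, $\cN\cap[0,N]$ is a disjoint union of translates of $\cN_J$ and at most $2^J$ further points.
\end{rem}

\section{Notation}

We give $G$ a right-invariant Riemannian metric, and $\X$ the quotient metric. An element $h\in G$ acts on $\X$ with Lipschitz constant $O(\|h\|^2)$. We write $\inj(x)\le1$ for the injectivity radius, and $\|f\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant. Implied constants in statements about $\X$ may depend on $\Gamma$, but never on $\ell$.

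We use exponential mixing \cite{Rat,KM}: there are $\tau>0$ and an $L^2$ Sobolev norm $\mathcal S$ such that
\begin{equation}\label{eq:mix}
\bigl|\mu_\X\bigl((f_1\circ h)f_2\bigr)-\mu_\X(f_1)\mu_\X(f_2)\bigr|\ll\|h\|^{-\tau}\mathcal S(f_1)\mathcal S(f_2)\qquad(h\in G).
\end{equation}
By smoothing, after decreasing $\tau$, this also holds with $\|\cdot\|_\Lip$ in place of $\mathcal S$.

For a bounded set $U\subset\R$, let $|U|_\delta$ be the number of intervals $[j\delta,(j+1)\delta)$, $j\in\Z$, that meet $U$. The letter $C$ denotes absolute constants which may change from line to line. The next two facts follow from their discrete versions by rounding to $\delta\Z$; see \cite[\S2]{OSW}. The Pl\"unnecke--Ruzsa and Ruzsa triangle inequalities give
\begin{equation}\label{eq:PR}
\frac{|U_1+\dots+U_k|_\delta}{|U|_\delta}\le C^k\prod_{i=1}^k\frac{|U+U_i|_\delta}{|U|_\delta},\qquad|U_1-U_2|_\delta\ll\frac{|U+U_1|_\delta|U+U_2|_\delta}{|U|_\delta}.
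\end{equation}
For the Balog--Szemer\'edi--Gowers theorem, let $K\ge2$ and $E\subset U_1\times U_2$. Suppose that $E$ meets at least $N^2/K$ squares of the $\delta$-grid, and that $U_1$, $U_2$ and $\{x+y:(x,y)\in E\}$ each meet at most $KN$ intervals. Then there are $U_i'\subset U_i$ with $|U_i'|_\delta\ge K^{-C}N$ and $|U_1'+U_2'|_\delta\le K^CN$.

We also use Mann's theorem \cite{Mann} in the following form. If $B\subset\Z_{\ge0}$ contains $0$ and $\#(B\cap[1,i])\ge i/k$ for all $i\ge1$, then every non-negative integer is a sum of $k$ elements of $B$.

A probability measure $\sigma$ on $[-1,1]$ is \emph{$(\ell,\delta)$-diffuse} if $\sigma(I)\le4|I|^{1/\ell}$ for every interval $I$ with $|I|\ge\delta$.

\section{A projection theorem}\label{sec:proj}

In this section $\ell\ge2$ is an integer, $\delta=2^{-n}$ with $n\in\N$, and all implied constants are absolute.

\subsection{Sums and Products}

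\begin{lem}\label{lem:ring}
There is an absolute constant $C_1$ with the following property. Let $2\le K\le\delta^{-\ell^{-C_1}}$. Suppose that $\Lambda\subset[0,1)$ carries a probability measure $\sigma$ with $\sigma(I)\le K|I|^{1/\ell}$ for all intervals with $|I|\ge\delta$. Then there are $s_1,\dots,s_q$ with $q\le\ell^{C_1}$, each a product of at most $\ell^{C_1}$ elements of $(\Lambda-\Lambda)\cup\{1/2\}$, such that
\[
|s_1\Lambda+\dots+s_q\Lambda|_\delta\ge\delta^{-1+1/\ell}.
\]
\end{lem}

\begin{proof}
Put $\e=1/(10\ell)$, $L=\ell^{C_0}$ and $m=\lfloor n/L\rfloor$. Here $C_0$ is a large absolute integer, and $C_1$ is much larger. Since $n\ge\ell^{C_1}$, the number $m$ exceeds any required power of $\ell$.

\emph{Step 1: branching levels.} For $i=m-1,\dots,0$ in turn, consider the dyadic intervals of length $2^{-iL}$. If the part of the current set in such an interval has diameter in $(2^{-j-1},2^{-j}]$ with $iL\le j<(i+1)L$, give the interval type $j$. Otherwise give it type $\infty$. Keep only the intervals of the type $j(i)$ of largest mass. Later stages delete whole intervals and so do not change this type. We obtain $\Lambda'\subset\Lambda$ with $\sigma(\Lambda')\ge(L+1)^{-m}$. Let $B=\{i:j(i)<\infty\}$. Then
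\begin{equation}\label{eq:branch}
\text{for all }b\in B,\ x\in\Lambda'\text{ there is }x'\in\Lambda'\text{ with }2^{-j(b)-2}<|x-x'|\le2^{-j(b)}.
\end{equation}
In an interval of type $\infty$, the set meets at most two intervals of the next generation. Hence $\Lambda'$ meets at most $2^{i+L\#(B\cap[0,i))}$ dyadic intervals of length $2^{-iL}$. Comparing masses gives
\begin{equation}\label{eq:dens}
\#(B\cap[0,i))\ge\frac i\ell-h\quad(0\le i\le m),\qquad h:=\frac{\log_2K+m\log_2(2L+2)}L\le\frac m{\sqrt L}.
\end{equation}

\emph{Step 2: multipliers of all sizes.} Let $b_0$ be the largest minimiser of $\#(B\cap[0,i))-i/(2\ell)$ over $0\le i\le m$. Then $b_0\le2\ell h$, and $\#(B\cap[b_0,b_0+i))>i/(2\ell)$ for $1\le i\le m-b_0$. In particular $b_0\in B$. Form the set consisting of $1$, the non-negative elements of $B-b_0$, and all integers $\ge m-b_0$. It satisfies the hypothesis of Mann's theorem with $k=4\ell$. So every integer $i$ with $4\ell b_0\le i<m$ is a sum of $4\ell$ elements of $B\cup\{b_0+1\}$.

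For each such element $b$, \eqref{eq:branch} gives an element of $\Lambda-\Lambda$ of modulus in $(2^{-(b+2)L},2^{-(b-1)L}]$. The product of these has modulus in $(2^{-(i+8\ell)L},2^{-(i-4\ell)L}]$. Given an integer $J$ with $(\e m-1)L\le J\le mL$, take $i=\lfloor J/L\rfloor-8\ell$ and multiply by $O(\ell L)$ factors $1/2$. We obtain a product $s(J)$ with
\[
2^{-J-1}<|s(J)|\le2^{-J}.
\]

\emph{Step 3: covering most levels.} Let $t$ be a uniformly random integer in $[\e m,m)$. By \eqref{eq:dens}, each integer in $[2\e m,m)$ lies in $B+t$ with probability at least $\e/(2\ell)$. Hence there are $\lceil2\ell/\e^2\rceil$ values of $t$ for which the sets $B+t$ cover a set $\mathcal I$ of at least $(1-4\e)m$ integers in $[0,m)$. Let $s_1,\dots,s_q$ consist of $16$ copies of $s(J)$ for each of these $t$ and each $J$ with $|J-tL|<L$. Put $\Sigma=s_1\Lambda'+\dots+s_q\Lambda'$.

\emph{Step 4: counting.} Fix a point of $\Sigma$, a representation of it, and $i=b+t\in\mathcal I$. Let $iL\le j<(i+1)L$. By \eqref{eq:branch}, each of the $16$ summands with multiplier $s(j-j(b))$ can be changed by an amount of modulus in $(2^{-j-3},2^{-j}]$. Different $j$ use different summands.

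The $16$ moduli at level $j$ add up to more than $2^{1-j}$. By the greedy algorithm, every number in $[0,2^{1-iL}]$ therefore exceeds some subset sum of all the moduli by at most $2^{1-(i+1)L}$. The subset sums of the signed changes are a translate of those of the moduli. So within distance $32\cdot2^{-iL}$ of our point there are $2^{L-7}$ points of $\Sigma$ which are $200\cdot2^{-(i+1)L}$-separated.

Apply this successively to the elements of $\mathcal I$, in increasing order. The stages after $i$ move a point by at most $64\cdot2^{-(i+1)L}$ in total. We obtain $2^{(L-7)\#\mathcal I}\ge\delta^{-1+1/\ell}$ points of $\Sigma$ which are $\delta$-separated.
\end{proof}

\subsection{Slabs and Tubes}

Identify $\R^3$ with the real polynomials of degree at most $2$, with the supremum norm on coefficients. For $\xi\in[-1,1]$, define a slab and a tube by
\begin{align*}
S_\xi^r(P)&=\{\tilde P:|\tilde P(\xi)-P(\xi)|\le r\},\\
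T_\xi^r(P)&=\{\tilde P\in S_\xi^r(P):|\tilde P'(\xi)-P'(\xi)|\le r\}.
\end{align*}

\begin{lem}\label{lem:sub}
Let $K\ge2$ and $0<r\le K^{-12\ell}$. Let $\sigma$ be $(\ell,r)$-diffuse and let $\nu$ be a probability measure on $[-1,1]^3$. Let $Q(P)$ be the cube of the $r$-grid containing $P$. Outside a set of $(\xi,P)$ of $\sigma\times\nu$-measure at most $1/K$,
\[
\nu(S_\xi^r(P))\le K^{C\ell}\nu(Q(P))^{1/3},\qquad\nu(T_\xi^r(P))\le K^{C\ell}\nu(Q(P))^{2/3}.
\]
\end{lem}

\begin{proof}
Let $(N,p)$ be $(S,1)$ or $(T,1/2)$, and put $\rho=K^{-12\ell}$. If $\xi_1,\xi_2,\xi_3$ are $\rho$-separated, then
\begin{equation}\label{eq:LW}
\int\frac{\prod_i\nu(N^r_{\xi_i}(P))^p}{\nu(Q(P))}\,d\nu(P)\le r^{-3}\int_{\R^3}\prod_i\nu(N^{10r}_{\xi_i}(P))^p\,dP\ll\rho^{-C}.
\end{equation}
The first inequality is obtained by summing over cubes. For slabs, the second is Fubini's theorem in the coordinates $P(\xi_i)$. For tubes, the $i$th factor is invariant under adding multiples of the polynomial $(X-\xi_i)^2$. These three polynomials form a basis of determinant $\gg\rho^3$, and we apply the Loomis--Whitney inequality in this basis.

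Suppose that $\nu(N^r_\xi(P))^{3p}>H\nu(Q(P))$ on a set of measure at least $1/(2K)$. By Jensen's inequality, this holds at $\xi_1,\xi_2,\xi_3$ simultaneously on a set of $\sigma^3\times\nu$-measure at least $(2K)^{-3}$. The triples which are not $\rho$-separated have measure at most $12(2\rho)^{1/\ell}\le\frac12(2K)^{-3}$. Now \eqref{eq:LW} gives $H\ll K^3\rho^{-C}$.
\end{proof}

\begin{prop}\label{prop:super}
There is an absolute constant $C_2$ with the following property. Let $1/\ell\le\alpha\le3-1/\ell$ and $2\le K\le\delta^{-\ell^{-C_2}}$. Let $\sigma$ be $(\ell,\delta)$-diffuse. Let $\nu$ be a probability measure on $[-1,1]^3$ with $\nu(B(P,r))\le Kr^\alpha$ for all $P$ and all $r\ge\delta$. Then
\[
(\sigma\times\nu)\bigl\{(\xi,P):\nu(S^\delta_\xi(P))\ge\delta^{\alpha/3}/K\bigr\}\le1/K .
\]
\end{prop}

\begin{proof}
Suppose not. Write $x\la y$ for $x\le K^{\ell^C}y$, where $C$ is absolute and independent of $C_2$, and $x\approx y$ for $x\la y\la x$. Put $N=\delta^{-\alpha/3}$ and $r=\delta^{1/(10\ell)}$.

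\emph{Step 1: a product structure.} By Lemma~\ref{lem:sub} at scale $r$, the pairs $(\xi,P)$ with
\[
\nu(S_\xi^\delta(P))\ge1/(KN)\qquad\text{and}\qquad\nu(S_\xi^r(P))\la r^{\alpha/3}
\]
have measure at least $1/(2K)$. Let $X_\xi\subset\delta\Z$ be the set of the corresponding values $P(\xi)$, rounded down. The two bounds give
\begin{equation}\label{eq:nc}
\#X_\xi\la N,\qquad\#(X_\xi\cap I)\la r^{\alpha/3}N\quad\text{for every interval $I$ of length }2r .
\end{equation}
Let $E_\xi=\{P:P(\xi)\in X_\xi+[0,\delta)\}$. By Jensen's inequality, the $\sigma^4$-average of $\nu(E_{\xi_1}\cap E_{\xi_2}\cap E_{\xi_3}\cap E_\xi)$ is at least $(2K)^{-4}$. The quadruples which are not $K^{-20\ell}$-separated contribute at most half of this. So we can fix $\xi_1,\xi_2,\xi_3$ and a set $D$ with $\sigma(D)\ga1$ such that, for each $\xi\in D$, the four points are $K^{-20\ell}$-separated and the intersection has $\nu$-measure $\ga1$. The intersection then meets $\ga N^3$ cubes of side $\delta$.

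Lagrange interpolation gives $P(\xi)=\sum_iL_i(\xi)P(\xi_i)$, with $|L_i(\xi)|\approx1$ on $D$. Put
\[
\zeta(\xi)=\frac{L_2(\xi)}{L_1(\xi)}=c\,\frac{\xi-\xi_1}{\xi-\xi_2},\qquad|c|\approx1 .
\]
Fix $\xi\in D$ and a popular value in $X_{\xi_3}$ of the third coordinate. We find $\ga N^2$ pairs $(x_1,x_2)\in X_{\xi_1}\times X_{\xi_2}$ for which the numbers $x_1+\zeta(\xi)x_2$ meet $\la N$ intervals of length $\delta$. The Balog--Szemer\'edi--Gowers theorem gives $Y_\xi\subset X_{\xi_1}$ and $Z_\xi\subset X_{\xi_2}$, each of cardinality $\ga N$, with $|Y_\xi+\zeta(\xi)Z_\xi|_\delta\la N$.

\emph{Step 2: one set with many multipliers.} Apply Cauchy--Schwarz to the sets $Y_\xi\times Z_\xi$. We obtain $\xi_0\in D$ and $D'\subset D$, with $\sigma(D')\ga1$, such that $Y_\xi\cap Y_{\xi_0}$ and $Z_\xi\cap Z_{\xi_0}$ have cardinality $\ga N$ for all $\xi\in D'$. Put $Z=Z_{\xi_0}$.

Write $U\sim U'$ if $|U|_\delta,|U'|_\delta\ga N$ and $|U+U'|_\delta\la N$. By \eqref{eq:PR} this relation is transitive, and $U\sim U'$ implies $U\sim\pm U$. It is preserved by a common dilation of modulus $\approx1$. Thus $Z\sim\pm Z$, and for $\xi\in D'$,
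\[
\zeta(\xi_0)Z\sim Y_\xi\cap Y_{\xi_0}\sim\zeta(\xi)(Z_\xi\cap Z)\sim\zeta(\xi)Z .
\]
Hence $|Z\pm zZ|_\delta\la N$ whenever $z=\zeta(\xi)/\zeta(\xi_0)$ with $\xi\in D'$.

On $D'$ the map $\xi\mapsto\zeta(\xi)/\zeta(\xi_0)$ has modulus $\approx1$ and changes distances by factors $\approx1$. Let $\Lambda$ be the part of its image in a most popular interval $[k,k+1)$. The normalised image of $\sigma|_{D'}$ on $\Lambda$ gives mass $\la|I|^{1/\ell}$ to intervals with $|I|\ge\delta$. Apply Lemma~\ref{lem:ring} to $\Lambda-k$, with $10\ell$ in place of $\ell$, and subtract one element of the resulting sumset from all the others. We obtain a $\delta$-separated set $\Sigma$ with $\#\Sigma\gg r/\delta$. Each of its elements is a sum of at most $\ell^C$ products, each of at most $\ell^C$ elements of $\mathcal E=(\Lambda-\Lambda)\cup\{1/2\}$.

\emph{Step 3: all of $\Sigma$ consists of multipliers.} Let $e\in\mathcal E$. By \eqref{eq:PR}, $|Z+Z+eZ|_\delta\la|Z|_\delta$; when $e=1/2$, first dilate by $2$. For $\Delta\ge\delta$, some interval of length $\Delta$ contains $\gg|Z|_\delta/|Z|_\Delta$ points of $Z$. Therefore
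\[
|Z+eZ|_\Delta\,|Z|_\delta/|Z|_\Delta\ll|Z+Z+eZ|_\delta,\qquad\text{and so}\qquad|Z+eZ|_\Delta\la|Z|_\Delta .
\]
For $0<|s|\le1$, take $\Delta=\delta/|s|$. Then \eqref{eq:PR} gives
\[
|Z+seZ|_\delta\ll|Z+sZ|_\delta\,\frac{|sZ+seZ|_\delta}{|sZ|_\delta}\la|Z+sZ|_\delta .
\]
The loss here is a fixed factor $K^{\ell^C}$. We may therefore iterate $\ell^C$ times, and then apply \eqref{eq:PR} with $\ell^C$ summands. This gives $|Z+sZ|_\delta\la N$ for every $s\in\Sigma$.

\emph{Step 4: the contradiction.} By Cauchy--Schwarz, for each $s\in\Sigma$ there are $\ga N^3$ quadruples in $Z^4$ with $|z_1-z_2+s(z_3-z_4)|\le\delta$. By \eqref{eq:nc}, those with $|z_3-z_4|\le r$ number $\la r^{\alpha/3}N^3$. Any other quadruple is counted for $O(1/r)$ values of $s$. Averaging over $\Sigma$, we get
\[
1\la r^{\alpha/3}+N\delta r^{-2}\le2\delta^{1/(30\ell^2)} .
\]
This is false if $C_2$ is large enough.
\end{proof}

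\subsection{Boxes}

Let $\mathcal R_\xi$ be the partition of $\R^3$ according to the rectangle of the $\delta^2\times\delta$ grid that contains $(P(\xi),P'(\xi))$. The next proposition is a form of the multislicing estimate of \cite{BH}, with polynomial constants.

\begin{prop}\label{prop:box}
There is an absolute integer $C_3\ge2$ with the following property. Let $\gamma=\ell^{-C_3}$, $n\ge\gamma^{-2}$ and $1/\ell\le\alpha\le3-1/\ell$. Let $\sigma$ be $(\ell,\delta)$-diffuse. Let $\nu$ be a finite measure on $[-1,1]^3$ with $\nu(B(P,r))\le r^\alpha$ for all $P$ and all $r\ge\delta^2$. Then
\[
(\sigma\times\nu)\bigl\{(\xi,P):\nu(\mathcal R_\xi(P))>\delta^{\alpha+\gamma}\bigr\}\le\delta^\gamma\,\nu(\R^3).
\]
\end{prop}

\begin{proof}
Put $K=\delta^{-2\gamma}$ and $K_1=\delta^{-\ell^{-C_2}}$. We will discard a bounded number of sets of measure $O(\nu(\R^3)/K)$; their total measure is at most $\delta^\gamma\nu(\R^3)$.

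Given $(\xi,P)$, let $R=\mathcal R_\xi(P)$. Let $T\supset R$ be the analogous atom for the $\delta\times\delta$ grid, and let $Q$ be the cube of the $\delta$-grid containing $P$. Each cube meets $O(1)$ atoms $T$. Summing over atoms, for fixed $\xi$, gives
\[
\int\frac{\nu(R)\,\nu(Q\cap T)}{\nu(T)\,\nu(Q\cap R)}\,d\nu\le\nu(\R^3),\qquad\int\frac{\nu(Q)}{\nu(Q\cap T)}\,d\nu\ll\nu(\R^3).
\]
Use Markov's inequality, and Lemma~\ref{lem:sub} for the normalisation of $\nu$. Since $\nu(\R^3)\le1$, we may assume that
\begin{equation}\label{eq:submod}
\nu(R)\le K^2\,\nu(T)\,\frac{\nu(Q\cap R)}{\nu(Q)}\le K^{C\ell}\,\nu(Q)^{2/3}\,\frac{\nu(Q\cap R)}{\nu(Q)} .
\end{equation}

Write $\nu(Q)=\delta^\alpha/H$, so that $H\ge1$. Let $\nu_Q$ be the normalised restriction of $\nu$ to $Q$, rescaled to the unit cube. It gives mass at most $Hr^\alpha$ to balls of radius $r\ge\delta$. The last fraction in \eqref{eq:submod} is at most the $\nu_Q$-mass of the slab $S_\xi^\delta$ through the rescaled point.

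If $H\le K_1$, Proposition~\ref{prop:super} bounds this mass by $\delta^{\alpha/3}/K_1$. If $H>K_1$, Lemma~\ref{lem:sub} bounds it by $K^{C\ell}(H\delta^\alpha)^{1/3}$. In both cases the exceptional set has $\sigma\times\nu_Q$-measure at most $1/K$. Hence $\nu(R)\le K^{C\ell}K_1^{-1/3}\delta^\alpha$, which is at most $\delta^{\alpha+\gamma}$ if $C_3$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm:eq}}

Fix a source with $\theta_0=0$ whose levels $k\le T-\ell$ are $\ell$-spread. Here $\ell\ge\ell_0$, and $\ell_0\ge5000$ is large in terms of $\Gamma$. Put
\[
y_k=a_ku(\theta_k)x,\qquad\eta_{k,j}=2^k(\theta_{k+j}-\theta_k)\in[-1,1].
\]
Then
\[
y_{k+j}=a_ju(\eta_{k,j})y_k,\qquad a_Tu(\theta)x=a_{T-k}u(\xi_k)y_k .
\]
The laws of $\eta_{k,j}$ and $\xi_k$ given $\cF_k$ depend only on $v_k$.

\subsection{Non-Escape of Mass}

\begin{lem}\label{lem:diff}
If $k+j\le T$, the laws of $\xi_k$ and $\eta_{k,j}$ given $v_k$ are $(2\ell,2^{-j})$-diffuse.
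\end{lem}

\begin{proof}
We show by induction on $i$ that $\mu_{k,v}(I)\le2^{-i}$ whenever $|I|\le4^{-i\ell}$ and $k+2i\ell\le T$. We have $\xi_k=\eta_{k,2\ell}+4^{-\ell}\xi_{k+2\ell}$. If $\xi_k\in I$, then $\eta_{k,2\ell}$ is within $4^{-\ell}$ of $I$. The latter event lies in $\cF_{k+2\ell}$, and it confines $\xi_k$ to an interval of length $5\cdot4^{-\ell}\le2^{-\ell}$. So it has probability at most $1/2$. Given $\cF_{k+2\ell}$, the variable $\xi_{k+2\ell}$ must then fall in an interval of length $4^{-(i-1)\ell}$, and the induction is complete.

Thus $\mu_{k,v}(I)\le2|I|^{1/(2\ell)}$ for $|I|\ge2^{k-T}$. For $\eta_{k,j}$, use $|\xi_k-\eta_{k,j}|\le2^{-j}$ and triple the interval.
\end{proof}

\begin{lem}\label{lem:esc}
For $k\le T$ and $r>0$, we have $\PP(\inj(y_k)\le r)\ll(r/\inj(x))^{1/(100\ell)}$.
\end{lem}

\begin{proof}
We use a Margulis function. The standard description of the cusps gives a discrete $\Gamma$-invariant set $\mathcal V\subset\R^2\setminus\{0\}$, empty if $\X$ is compact, with two properties. First, $|\det(w,w')|\ge1$ for $w,w'\in\mathcal V$ with $w'\neq\pm w$. Second,
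\[
\hgt(h\Gamma):=\max\bigl(1,\ \sup_{w\in h\mathcal V}\|w\|^{-2}\bigr)\asymp\inj(h\Gamma)^{-1}.
\]
Put $p=100\ell$. Any $p$ or fewer steps change $\hgt$ by a factor at most $2^{p+2}$.

Let $k+p\le T$, let $\eta=\eta_{k,p}$, and suppose that $\hgt(y_k)>2^{p+2}$. Let $w=(w_1,w_2)$ be the corresponding shortest vector. Its image under $a_pu(\eta)$ has norm less than $1$, and so is still a shortest vector. The inequality $|w_1+\eta w_2|\le2^{-p/4}\|w\|$ confines $\eta\in[-1,1]$ to an interval of length $8\cdot2^{-p/4}$. By Lemma~\ref{lem:diff} it has conditional probability at most $1/100$. When it fails, $\hgt(y_{k+p})\le2^{-p/2}\hgt(y_k)$. Since $2^{-1/2}+4/100<3/4$, we have in all cases
\[
\E\bigl[\hgt(y_{k+p})^{1/p}\mid\cF_k\bigr]\le\tfrac34\hgt(y_k)^{1/p}+16 .
\]
So $\E\hgt(y_k)^{1/p}\ll\hgt(x)^{1/p}$ for all $k\le T$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{Initial Dimension}

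The following argument is adapted from \cite{BHZ}.

\begin{lem}\label{lem:init}
Let $s\in\N$, $2s\le k\le T$ and $\inj(x)\ge2^{-s/2}$. Then for all $z\in\X$,
\[
\PP(y_k\in B(z,2^{-6s}))\ll2^{-s/(200\ell)} .
\]
\end{lem}

\begin{proof}
We may assume that $s$ is large. Condition on $\cF_{k-s}$. Suppose that $a_su(\eta)y_{k-s}$ and $a_su(\eta')y_{k-s}$ both lie in the ball, where $\eta,\eta'\in[-1,1]$ and $|\eta-\eta'|\ge2^{-s}$. Their images under $a_{-2s}$ are
\[
y=u(2^{-s}\eta+\eta_{k-2s,s})\,y_{k-2s}\qquad\text{and}\qquad u(t)y,\quad\text{with }2^{-2s}\le|t|\le2^{1-s}.
\]
These two points are at distance $O(2^{-4s})$. Hence $\inj(y)\ll2^{-s}$, and so $\inj(y_{k-2s})\ll2^{-s}$. By Lemma~\ref{lem:esc} this has probability $O(2^{-s/(200\ell)})$. If there is no such pair, $\eta_{k-s,s}$ must fall in an interval of length $2^{-s}$, and Lemma~\ref{lem:diff} applies.
\end{proof}

\subsection{Induction Step}

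Put $\beta=\ell^{-2}$ and $\gamma=\ell^{-2C_3}$. We will use Proposition~\ref{prop:box} with $\ell^2$ in place of $\ell$.

\begin{lem}\label{lem:step}
Let $n\ge\gamma^{-2}$, $c\ge5n$ and $k\le T-n$ be integers. Let $\beta\le\alpha\le3-\beta$ and $m>0$. Let $\Omega\in\cF_k$ be an event on which $\inj(y_k)\ge2^{-n}$, and suppose that
\[
\PP\bigl(\Omega\cap\{y_k\in B(z,2^{-c-i})\}\bigr)\le m\,2^{-\alpha i}\qquad(z\in\X,\ i\in\Z,\ |i|\le n).
\]
Then there is $\Omega'\subset\Omega$ in $\cF_{k+n}$ with $\PP(\Omega\setminus\Omega')\le2^{-\gamma n}$ and
\[
\PP\bigl(\Omega'\cap\{y_{k+n}\in B(z,2^{-c})\}\bigr)\ll\#V_k\cdot2^{-\gamma n}\,m\qquad(z\in\X).
\]
\end{lem}

\begin{proof}
Put $\delta=2^{-n}$, $\rho=2^{n-c}\le\delta^4$ and $\eta=\eta_{k,n}$. Identify $W\in\mathfrak{sl}_2(\R)$ with the quadratic polynomial $P_W(t)$ given by the upper right entry of $\Ad(u(t))W$. The upper left entry of that matrix is $-\frac12P_W'(t)$.

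Partition $\{\inj\ge\delta\}$ into Borel cells $U_j\subset\exp(\rho[-1,1]^3)z_j$, where the points $z_j$ lie in this set and are at mutual distance $\gg\rho$. On $\{y_k\in U_j\}$, write $y_k=\exp(\rho W)z_j$. For $v\in V_k$, let $\nu_{v,j}$ be the law of $P_W$ restricted to the event $\Omega\cap\{v_k=v,\ y_k\in U_j\}$. The hypothesis gives
\[
\nu_{v,j}(B(P,r))\ll m\delta^{-\alpha}r^\alpha\qquad(r\ge\delta^2).
\]
On this event, $(\eta,P_W)$ has law $\sigma_v\times\nu_{v,j}$, where $\sigma_v$ is $(\ell^2,\delta)$-diffuse by Lemma~\ref{lem:diff}. Apply Proposition~\ref{prop:box} to a suitable multiple of each $\nu_{v,j}$, and remove the exceptional events. We obtain $\Omega'$ with $\PP(\Omega\setminus\Omega')\le\delta^\gamma$, on which
\begin{equation}\label{eq:atom}
\nu_{v,j}(\mathcal R_\eta(P_W))\ll m\delta^\gamma .
\end{equation}

Now fix $z$ and the value of $\eta$, and put $b=a_nu(\eta)$. The set $b^{-1}B(z,2^{-c})$ has diameter $O(\rho)$, so it meets $O(1)$ cells. On the cell $U_j$ we have
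\[
b\exp(\rho W)z_j=\exp(\rho\Ad(b)W)\,bz_j,\qquad\|\rho\Ad(b)W\|\ll\delta^3,\qquad\inj(bz_j)\gg\delta^2 .
\]
So if the points with coordinates $W$ and $W'$ are both sent into the ball, then $\|\Ad(b)(W-W')\|\ll\delta$. This implies $|P_{W-W'}(\eta)|\ll\delta^2$ and $|P'_{W-W'}(\eta)|\ll\delta$. The preimage of the ball therefore meets $O(1)$ atoms of $\mathcal R_\eta$ in each cell. Apply \eqref{eq:atom}, integrate in $\eta$, and sum over $v$.
\end{proof}

\subsection{Induction}

Take $A=20C_3$, so that $\ell^{-A}=\gamma^{10}$, and assume all the hypotheses of Theorem~\ref{thm:eq}. The theorem is trivial unless $T\ge\ell^A$ and $\inj(x)\ge2^{-T/\ell^A}$, so we assume this too. Define the integers
\[
n=\Bigl\lfloor\frac{\gamma^2T}{1000}\Bigr\rfloor,\qquad R=\frac{10n}\gamma,\qquad L=\frac{20R}\beta,\qquad J=\frac{300}{\gamma^2}.
\]
Then $n\ge\gamma^3T\ge\gamma^{-7}$, and hence $T/\ell^A\le\gamma^7n$. Also $L+Jn+R/2\le T$.

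\begin{lem}\label{lem:ind}
Let $k=T-R/2$. There is an event $\Omega\in\cF_k$ of probability $1-O(2^{-\gamma n/2})$ such that
\[
\PP\bigl(\Omega\cap\{y_k\in B(z,2^{-R})\}\bigr)\le2^{-(3-2\beta)R}\qquad(z\in\X).
\]
\end{lem}

\begin{proof}
Define $\Psi:\R\to\R$ by $\Psi(5n)=0$, with $\Psi'(c)$ equal to the point of $[-\beta,3-3\beta]$ nearest to $4-c/R$. Then $\Psi'$ is $1/R$-Lipschitz. It equals $3-3\beta$ for $c\le R$ and $-\beta$ for $c\ge5R$. Hence $\Psi\le15R$ everywhere, and $\Psi\le0$ outside $(5n,L)$. For $0\le j\le J$ put
\[
\phi_j(c)=2\beta(c-5n)+\tfrac jJ\Psi(c),\qquad k_j=k-(J-j)n\ge L .
\]
Then $\beta\le\phi_j'\le3-\beta$, and $\phi_{j+1}-\phi_j\le15R/J=\gamma n/2$. We construct events $\Omega_j\in\cF_{k_j}$ with
\begin{equation}\label{eq:prof}
\PP\bigl(\Omega_j\cap\{y_{k_j}\in B(z,2^{-c})\}\bigr)\le2^{-\phi_j(c)}\qquad(z\in\X,\ c=0,1,\dots,2L).
\end{equation}

For $c\le5n$ this is trivial, because $\phi_j(c)\le0$. For $5n<c\le2L$, Lemma~\ref{lem:init} with $s=\lfloor c/6\rfloor$ gives the bound $2^{-2\beta c}$ at every time $k_j$, with no event removed. So \eqref{eq:prof} holds for $j=0$ with the sure event. It also holds for every $j$ when $c\ge L$.

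Suppose that $\Omega_j$ has been constructed. Remove from it the event $\inj(y_{k_j})<2^{-n}$, which has probability $O(2^{-\gamma n})$ by Lemma~\ref{lem:esc}. Fix an integer $c$ with $5n<c<L$, and put $\alpha=\phi_j'(c)$. For $|i|\le n$,
\[
\phi_j(c+i)\ge\phi_j(c)+\alpha i-n^2/R=\phi_j(c)+\alpha i-\gamma n/10 .
\]
So Lemma~\ref{lem:step} applies with $m=2^{-\phi_j(c)+\gamma n/10}$. After removing an event of probability at most $2^{-\gamma n}$, it bounds the mass of each ball of radius $2^{-c}$ at time $k_{j+1}$ by
\[
O\bigl(2^{\gamma^7n}\,2^{-\gamma n}\,2^{-\phi_j(c)+\gamma n/10}\bigr)\le2^{-\phi_j(c)-\gamma n/2}\le2^{-\phi_{j+1}(c)} .
\]
Let $\Omega_{j+1}$ be what remains after doing this for every such $c$.

The total probability removed is $O(JL2^{-\gamma n})=O(n^22^{-\gamma n})=O(2^{-\gamma n/2})$. Finally, $\phi_J(R)=(3-\beta)(R-5n)\ge(3-2\beta)R$, so we may take $\Omega=\Omega_J$.
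\end{proof}

\subsection{Proof of Theorem \ref{thm:eq}}

We may assume that $\mu_\X(f)=0$ and $\|f\|_\Lip\le1$. Put $s=R/2$, $k=T-s$ and $\rho=2^{-R}$. Take $\Omega$ from Lemma~\ref{lem:ind}. By Lemma~\ref{lem:esc}, we may also assume that $\inj(y_k)\ge\rho$ on $\Omega$. For $v\in V_k$ let
\[
f_v(y)=\int f(a_su(\xi)y)\,d\mu_{k,v}(\xi),\qquad\text{so that}\qquad\E f(a_Tu(\theta)x)=\E f_{v_k}(y_k).
\]
We have
\[
\|f_v\|_2^2=\iint\mu_\X\bigl((f\circ u(2^s(\xi-\xi')))\,f\bigr)\,d\mu_{k,v}(\xi)\,d\mu_{k,v}(\xi').
\]
Use Lemma~\ref{lem:diff} where $|\xi-\xi'|\le2^{-s/2}$, and \eqref{eq:mix} elsewhere. This gives $\|f_v\|_2^2\ll2^{-s/(4\ell)}$.

The function $f_v$ is $O(2^s)$-Lipschitz, so it is within $O(2^s\rho)$ of its average over a ball of radius $\rho$. By Fubini's theorem and Lemma~\ref{lem:ind},
\[
\E\bigl[1_\Omega\,|f_v(y_k)|\bigr]\ll2^s\rho+\rho^{-2\beta}\|f_v\|_1\ll2^{-R/2}+2^{2\beta R-R/(16\ell)}\ll2^{-R/(20\ell)} .
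\]
Sum over the at most $2^{\gamma^7n}$ states, and add the probability of the complement of $\Omega$. The result is $O(2^{-\gamma n/2})$, which is $O(2^{-T/\ell^A})$. \qed

\section{Birkhoff sums}

From now on $\Gamma=\SL_2(\Z)$, and we view $\X$ as the space of unimodular lattices in $\R^2$. We fix a source satisfying Condition (SM), on which implied constants may depend. Put
\[
y_k=a_ku(\theta_k)\Gamma,\qquad z_t=a_tu(\theta)\Gamma=\bigl\{(2^{t/2}(q\theta-p),\,2^{-t/2}q):p,q\in\Z\bigr\}.
\]
Let $k_0$ be a level from which Condition (SM) holds. Apply Lemma~\ref{lem:diff} to the source started at $k_0$, and let $T\to\infty$. It follows that the law of $\theta$ has no atoms, so $\theta$ is almost surely irrational.

\begin{lem}\label{lem:cond}
For integers $0\le k\le t$ with $t\ge1$, and bounded Lipschitz $f$,
\[
\E\bigl|\E[f(z_t)\mid\cF_k]-\mu_\X(f)\bigr|\ll2^{-(t-k)/t^{1/100}}\|f\|_\Lip .
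\]
\end{lem}

\begin{proof}
We may assume that $t$ is large and, by the tower property, that $k\ge k_0$. We may then assume that $t-k\ge t^{1/100}$. Put $\ell=\lceil t^{\kappa_0}\rceil$ and $w=(t-k)/t^{1/300}$. Since $200\ell^A\le t^{1/300}$, Theorem~\ref{thm:eq} applies to the source started at $(k,v_k)$, with $T=t-k$ and $x=y_k$. The conditional error is $O(\inj(y_k)^{-1}2^{-w}\|f\|_\Lip)$.

The point $y_{k_0}$ lies in a fixed compact set. So Lemma~\ref{lem:esc}, for the source started at $k_0$, gives $\PP(\inj(y_k)\le2^{-w/2})\ll2^{-w/(200\ell)}$. The lemma follows.
\end{proof}

Our observables are discontinuous, and we use the averaged regularity of \cite{AG}. Put $\osc_\e f(y)=\sup_{d(y,y')<\e}|f(y)-f(y')|$. A Borel function $f$ with $|f|\le1$ is \emph{$M$-regular}, where $M\ge1$, if $\mu_\X(\osc_\e f)\le M\e$ for all $\e>0$. For such $f$ and $0<\e\le1$, define
\[
f^+(y)=\sup_{y'}\bigl(f(y')-2d(y,y')/\e\bigr),\qquad f^-=-(-f)^+ .
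\]
Then $f^-\le f\le f^+$, $\|f^\pm\|_\Lip\le3/\e$ and $\mu_\X(f^+-f^-)\le2M\e$. Lemma~\ref{lem:cond} and a suitable choice of $\e$ give
\begin{equation}\label{eq:cond}
\E\bigl|\E[f(z_t)\mid\cF_k]-\mu_\X(f)\bigr|\ll M\,2^{-(t-k)/(2t^{1/100})} .
\end{equation}
We call a function \emph{regular} if it is a constant multiple of an $M$-regular function for some $M$.

\begin{prop}\label{prop:birk}
Let $f$ be regular, and put $S_N=\sum_{t=1}^N(f(z_t)-\mu_\X(f))$.
\begin{itemize}
\item[(i)] If $N^{1/10}\le a<a+n\le N$, then $\E\max_{a\le b\le a+n}|S_b-S_a|^2\ll n\log^2(2n)$.
\item[(ii)] For every $\e>0$, almost surely $S_N=O(N^{1/2}\log^{3/2+\e}N)$.
\item[(iii)] $S_N/\sqrt N$ converges in law to the centred normal distribution of variance $\sigma_f^2=\sum_{j\in\Z}c_j$, where $c_j=\mu_\X((f\circ a_j)f)-\mu_\X(f)^2$.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $\mu_\X(f)=0$ and $|f|\le1$. Put $X_t=f(z_t)$. By \eqref{eq:mix} applied to $f^+$, the numbers $c_j$ decay exponentially.

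Let $N^{1/10}\le s\le N$ and $j\ge s+N^{1/20}/3$. The point $z'=a_su(\theta_j)\Gamma$ is $\cF_j$-measurable and lies within $O(2^{s-j})$ of $z_s$. Also
\[
|X_s-f(z')|\le(f^+-f^-)(z_s)+O(2^{s-j}/\e).
\]
Taking $\e=N^{-5}$ and using Lemma~\ref{lem:cond}, we get
\begin{equation}\label{eq:freeze}
\E|X_s-f(z')|\ll N^{-5}.
\end{equation}

We claim that for $k\ge0$ and $k+N^{1/10}\le s\le t\le N$,
\begin{equation}\label{eq:two}
\E\bigl|\E[X_s\mid\cF_k]\bigr|+\E\bigl|\E[X_sX_t\mid\cF_k]-c_{t-s}\bigr|\ll N^{-5}.
\end{equation}
The first term is covered by \eqref{eq:cond}. If $t-s\le N^{1/20}$, apply \eqref{eq:cond} at time $s$ to $f\cdot(f\circ a_{t-s})$, which is $O(2^{t-s})$-regular. Otherwise put $j=\lfloor(s+t)/2\rfloor$, replace $X_s$ by $f(z')$ using \eqref{eq:freeze}, and apply \eqref{eq:cond} to $\E[X_t\mid\cF_j]$. In this case $c_{t-s}$ is negligible. This proves the claim.

Taking $k=0$ in \eqref{eq:two}, we see that
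\begin{equation}\label{eq:var}
\E\Bigl(\sum_{t\in I}X_t\Bigr)^2\ll\#I\qquad\text{for every set of integers }I\subset[N^{1/10},N].
\end{equation}
The Rademacher--Menshov maximal inequality now gives (i). Hence $\E\max_{b\le N}|S_b|^2\ll N\log^2N$, and the Borel--Cantelli lemma along $N=2^j$ gives (ii).

For (iii), cut $[1,N]$ alternately into gaps of length $2\lceil N^{1/10}\rceil$ and blocks of length $B=\lfloor N^{1/4}\rfloor$, starting with a gap. There are $(1+o(1))N/B$ complete blocks. By \eqref{eq:var}, the terms outside them contribute $o(\sqrt N)$ in $L^2$. Let $Y_j$ be the sum over the $j$th block, and let $\mathcal G_j$ be the $\sigma$-algebra at the middle of the preceding gap. By \eqref{eq:two}, in $L^1$ we have
\[
\E[Y_j\mid\mathcal G_j]=O(N^{-4}),\qquad\E[Y_j^2\mid\mathcal G_j]=\sigma_f^2B+O(1).
\]
Since $|Y_j|\le B=o(\sqrt N)$, it follows that for fixed $w\in\R$,
\[
\E\bigl[e^{iwY_j/\sqrt N}\mid\mathcal G_j\bigr]=1-\frac{w^2\sigma_f^2B}{2N}+o(B/N)
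\]
in $L^1$, uniformly in $j$. By \eqref{eq:freeze}, $Y_1+\dots+Y_{j-1}$ is within $O(N^{-4})$ in $L^1$ of a $\mathcal G_j$-measurable variable. Removing the blocks one at a time, starting from the last, we find that the characteristic function of $N^{-1/2}\sum_jY_j$ tends to $e^{-w^2\sigma_f^2/2}$.
\end{proof}

\section{The function \texorpdfstring{$f_F$}{fF}}

Call a non-zero vector $w$ of a lattice $y\in\X$ \emph{minimal} if the only lattice points in $[-|w_1|,|w_1|]\times[-|w_2|,|w_2|]$ are $0$ and $\pm w$. By Minkowski's theorem, $|w_1w_2|\le1$ for such $w$. Following \cite{AG}, for Lipschitz $F:[0,1]\to\R$ we put
\[
f_F(y)=\sum_{w\in y\text{ minimal},\ 1\le w_2<\sqrt2}F(|w_1w_2|).
\]
The best approximations with $q\ge2$ are exactly the convergents with $q_k\ge2$. So for irrational $\theta$,
\begin{equation}\label{eq:corr}
\sum_{t=1}^Nf_F(z_t)=\sum_{k:\ 2\le q_k<2^{(N+1)/2}}F(\Theta_k).
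\end{equation}

\begin{lem}\label{lem:reg}
The function $f_F$ is regular, and $\mu_\X(f_F)=\frac{\log2}{2\lambda}\DL(F)$.
\end{lem}

\begin{proof}
The sum defining $f_F$ has at most two terms. Otherwise two of the vectors would have first coordinates of the same sign, and their difference would lie in the rectangle of one of them.

Let $\e$ be small. Suppose that $y$ has no non-zero vector in $[-4,4]^2$ within distance $C\e$ of the lines $w_1=0$, $w_2=0$, $w_2=1$ and $w_2=\sqrt2$. By Siegel's mean value theorem, this excludes a set of measure $O(\e)$. For lattice vectors $w$ and $w'$, the comparison of $|w_i|$ with $|w_i'|$ is decided by the signs of the $i$th coordinates of the lattice vectors $w\pm w'$. So an $\e$-perturbation of $y$ does not change which vectors are counted, and $\osc_\e f_F(y)\ll\e$. Hence $f_F$ is regular.

Lebesgue measure on $[0,1]$ is produced by a source satisfying Condition (SM). For this source, compare \eqref{eq:corr} and Proposition~\ref{prop:birk}(ii) with the classical L\'evy--Khintchine and Doeblin--Lenstra laws. This gives the value of the mean.
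\end{proof}

\section{Proof of Theorem \ref{thm:dio}}

\begin{proof}[Proof of \textup{(ii)} and \textup{(iii)}]
Put $T_N=\lfloor2\log_2q_N\rfloor$. Let $S$ and $S'$ be the sums of Proposition~\ref{prop:birk} for the functions $f_{F-\DL(F)}$ and $f_1$ respectively. By \eqref{eq:corr} and Lemma~\ref{lem:reg},
\[
\sum_{k=1}^NF(\Theta_k)-N\DL(F)=S_{T_N}+O(1),\qquad N-\frac{\log q_N}\lambda=S'_{T_N}+O(1).
\]
Proposition~\ref{prop:birk}(ii) first shows that $T_N\asymp N$ almost surely, and then gives both error terms in (ii).

In particular $T_N=T_N^0+o(N^{2/3})$ almost surely, where $T_N^0=\lfloor2\lambda N/\log2\rfloor$. By Proposition~\ref{prop:birk}(i), replacing $T_N$ by $T_N^0$ changes $S$ and $S'$ by $o(\sqrt N)$ in probability. So Proposition~\ref{prop:birk}(iii) gives (iii).

Finally, apply Proposition~\ref{prop:birk}(ii) to $\int_0^1f\circ a_s\,ds$, for $f$ in a countable dense set of compactly supported Lipschitz functions. Almost surely the trajectory $(a_tu(\theta)\Gamma)_{t\ge0}$ equidistributes in $\X$. By \cite[\S13]{SW}, this implies that the orbit of the fractional part of $\theta$ under the Gauss map equidistributes for the Gauss measure. That is, $\theta$ is normal for continued fractions.
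\end{proof}

\begin{proof}[Proof of \textup{(i)}]
We follow the dynamical approach of \cite{KM}. Put $\psi_j=\min(1,2^j\psi(2^j))$. The series $\sum\psi_j$ and $\sum\psi(q)$ converge or diverge together.

Suppose that they converge. For large $j$, a solution with $2^j\le q<2^{j+1}$ gives a vector of $z_{2j}$ in $[-\psi_j,\psi_j]\times[1,2]$. By Siegel's theorem, the set of lattices meeting this rectangle has measure at most $2\psi_j$, and its indicator function is $O(1)$-regular. By \eqref{eq:cond}, the event has probability at most $2\psi_j+O(j^{-2})$. The Borel--Cantelli lemma shows that $\PP(\theta\in W(\psi))=0$.

Suppose that they diverge. Put $t_j=2j+\lceil\log_2(1/\psi_j)\rceil$. Since $\psi_{j+1}\le2\psi_j$, we have $t_{j+1}\ge t_j+1$. A non-zero vector of $z_{t_j}$ of norm at most $\sqrt{\psi_j}/2$ gives a pair with
\[
1\le q\le2^j,\qquad|q\theta-p|<2^{-j}\psi_j\le\psi(q).
\]
As $\theta$ is irrational, it suffices to show that such a vector exists for infinitely many $j$.

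The set of lattices with a non-zero vector of norm at most $\sqrt{\psi_j}/4$ has measure $\asymp\psi_j$. Let $\chi_j$ be the convolution of its indicator function with a fixed smooth probability density supported in $\{h\in G:\|h\|\le2\}$. Where $\chi_j>0$, there is a vector of the required length. Moreover
\[
0\le\chi_j\le1,\qquad\|\chi_j\|_\Lip\ll1,\qquad\mu_\X(\chi_j)\asymp\psi_j,\qquad\mathcal S(\chi_j)\ll\sqrt{\psi_j}.
\]
Put $Y_j=\chi_j(z_{t_j})$. By Lemma~\ref{lem:cond}, $\E Y_j=\mu_\X(\chi_j)+O(j^{-3})$. We claim that for $i\le j$,
\[
|\operatorname{Cov}(Y_i,Y_j)|\ll2^{-\tau(j-i)/2}\sqrt{\psi_i\psi_j}+j^{-3}.
\]
If $t_j-t_i\le\sqrt{t_j}$, apply Lemma~\ref{lem:cond} at time $t_i$ to $\chi_i\cdot(\chi_j\circ a_{t_j-t_i})$, whose Lipschitz norm is $O(2^{\sqrt{t_j}})$. Then use \eqref{eq:mix}. Otherwise put $k=\lfloor(t_i+t_j)/2\rfloor$. Then $Y_i$ is within $O(2^{t_i-k})$ of an $\cF_k$-measurable variable, and we apply Lemma~\ref{lem:cond} to $\E[Y_j\mid\cF_k]$. This proves the claim.

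Thus $\sum_{j\le n}Y_j$ has mean $\gg\sum_{j\le n}\psi_j-O(1)$ and variance $\ll\sum_{j\le n}\psi_j+1$. By Chebyshev's inequality these increasing sums tend to infinity in probability, and hence almost surely. So $Y_j>0$ for infinitely many $j$, and $\PP(\theta\in W(\psi))=1$.
\end{proof}

\end{document}
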